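\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Nonlinear Landau damping in a magnetic field]{Nonlinear Landau damping for the Vlasov--Poisson system in a uniform magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A magnetic field suppresses Landau damping across the field lines, and the mathematical theory of damping for the magnetized Vlasov--Poisson system has been confined to the linearized equation. We consider the nonlinear system on the torus with a constant field $w$. Landau damping is proved for small Gevrey perturbations of Penrose stable equilibria, with any Gevrey exponent $s>\frac13$, provided that $\inf_{k\neq0}|k|^2|w\cdot k|>0$. For Maxwellians this Diophantine condition is also necessary: when it fails, the electric field does not decay uniformly on any neighborhood of the equilibrium. The main observation is that gyration around the field damps one derivative of the density perpendicular to $w$, on average in time. Together with the derivative gained from the Poisson equation, this exactly offsets the two derivatives lost to small divisors along $w$.
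\end{abstract}

\maketitle

\section{Introduction and Main Results}\label{sec1}

A collisionless plasma in a constant magnetic field $w\in\R^3\setminus\{0\}$ is described, in the electrostatic approximation, by the Vlasov--Poisson system
\begin{equation}\label{VP}
\left\{
\begin{aligned}
&\partial_tF+v\cdot\nabla_xF+(E+v\times w)\cdot\nabla_vF=0,\\
&E=-\nabla\phi,\quad -\Delta\phi=\rho-\bar\rho,\quad \rho=\int_{\R^3}F\,dv,\\
&F|_{t=0}=F_0.
\end{aligned}
\right.
\end{equation}
Here $F(t,x,v)$ is the distribution function, $x\in\T^d:=(\R/2\pi\Z)^d$, $v\in\R^3$, and $\bar\rho$ is the mean of $\rho$. The main case is $d=3$. The cases $d=1,2$ describe solutions independent of the remaining space variables, and we regard $\Z^d$ as a subset of $\Z^3$. Every function $\mu(v)$ that is \emph{gyrotropic}, that is, invariant under rotations about $w$, is an equilibrium. Landau damping is the decay of $E$ for solutions that start near a stable equilibrium.

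In the case $w=0$, the linear theory goes back to Landau \cite{Landau} and Penrose \cite{Penrose}. Mouhot--Villani \cite{MV} proved nonlinear damping for analytic and some Gevrey data. The range $s>\frac13$ of Gevrey exponents was reached by Bedrossian--Masmoudi--Mouhot \cite{BMM}, a shorter proof was given by Grenier--Nguyen--Rodnianski \cite{GNR}, and the endpoint was treated in \cite{IPWW}. For obstructions at lower regularity, see \cite{LZ,Bed}.

In the case $w\neq0$, much less is known. Bernstein \cite{Bern} found that waves propagating perpendicular to $w$ are not damped. For the linearized system on $\T^3$ with $w$ along a coordinate axis, Bedrossian--Wang \cite{BW} decomposed the perpendicular modes into such waves and proved that the other modes are damped; see also \cite{CDRW}. A different magnetized model is studied in the preprint \cite{Ma}. To our knowledge, it has remained open whether nonlinear Landau damping holds for \eqref{VP} on $\T^3$, for any $w\neq0$.

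A similar degeneracy occurs in magnetohydrodynamics, where it can be removed by tilting the field. Chen--Zhang--Zhou \cite{CZZ} observed that a Diophantine condition on $w$ turns damping along $w$ into full damping, with a loss of derivatives; see \cite{WXZ,QWXZ,QSWX} for compressible flows. For the inviscid resistive isentropic system, Li--Qiao \cite{LQ} found a further mechanism. The coupling of the velocity with the background field damps the derivatives of the density \emph{perpendicular} to $w$, and this combines with the Diophantine condition to give decay. In this paper we use a Diophantine condition, as they do, to determine the fields for which Landau damping holds near a Maxwellian.

Replacing $F$ by $|w|F(t/|w|,x,|w|v)$, we may and do assume that $|w|=1$. The Diophantine condition that we need is
\begin{equation}\label{Dio}
|w\cdot k|\geq\frac{c_0}{|k|^2},\qquad\forall k\in\Z^d\setminus\{0\},
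\end{equation}
for some $c_0>0$. Set $Jv:=v\times w$, write $F=\mu+f$, and define the profile
\[
g(t,x,v):=f\Big(t,\,x+\int_0^te^{\tau J}v\,d\tau,\,e^{tJ}v\Big),
\]
which is constant in time under the free magnetized flow. We use
\[
\hat f(k,\eta)=(2\pi)^{-d}\iint e^{-ik\cdot x-i\eta\cdot v}f\,dxdv,\qquad
\hat\mu(\eta)=\int e^{-i\eta\cdot v}\mu\,dv,
\]
and write $\rho_k$ for the Fourier coefficients of $\rho$. We put $\jb z=(1+|z|^2)^{1/2}$ and $\jb{k,\eta}=\jb{(k,\eta)}$, and $a\lesssim b$ means $a\leq Cb$. For fixed $s\in(\frac13,1)$, set
\[
\|f\|_\lambda^2:=\sum_{|\alpha|\leq2}\sum_{k\in\Z^d}\int_{\R^3}e^{2\lambda\jb{k,\eta}^s}|\partial_\eta^\alpha\hat f(k,\eta)|^2d\eta .
\]
Finally, for $k\neq0$, denote
\begin{equation}\label{KD}
\begin{gathered}
\xi_k(t):=\int_0^te^{-\tau J}k\,d\tau,\qquad K_k(t):=\frac{k\cdot\xi_k(t)}{|k|^2}\hat\mu(\xi_k(t)),\\
D_k(\zeta):=1+\int_0^\infty e^{-\zeta t}K_k(t)\,dt .
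\end{gathered}
\end{equation}
The equilibrium $\mu$ is assumed to be real and gyrotropic, and to satisfy
\begin{gather}
\sum_{|\alpha|\leq2}|\partial^\alpha\hat\mu(\eta)|\leq C_\mu e^{-\lambda_1|\eta|^s},\label{mu}\\
|D_k(\zeta)|\geq\kappa_0,\qquad\forall k\in\Z^d\setminus\{0\},\ \re\zeta\geq0,\label{Pen}
\end{gather}
for some positive constants $C_\mu,\lambda_1,\kappa_0$. Condition \eqref{Pen} is the Penrose stability condition.

Our main results are the following.

\begin{theorem}\label{th1}
Let $\frac13<s<1$ and $0<\lambda_\infty<\lambda_0<\lambda_1$. Assume \eqref{Dio}, \eqref{mu} and \eqref{Pen}. Then there are positive constants $\varepsilon_0,c,C$ such that the following hold whenever $\varepsilon:=\|F_0-\mu\|_{\lambda_0}\leq\varepsilon_0$.

(i) System \eqref{VP} has a global smooth solution, which is unique in the class $\jb v^2f\in C([0,\infty);H^3)$. It satisfies
\[
\|g(t)\|_{\lambda_\infty}\leq C\varepsilon,\qquad
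|\rho_k(t)|\leq C\varepsilon e^{-\lambda_\infty\jb{k,\xi_k(t)}^s}\quad(k\neq0).
\]

(ii) There is a function $g_\infty$ such that, for all $t\geq0$,
\[
\|E(t)\|_{L^\infty}+\|g(t)-g_\infty\|_{\lambda_\infty}\leq C\varepsilon e^{-ct^{s/3}}.
\]
\end{theorem}

\begin{theorem}\label{th2}
Let $\mu(v)=n_0(2\pi\theta)^{-3/2}e^{-|v|^2/(2\theta)}$ with arbitrary $n_0,\theta>0$. Let $\frac13<s<1$ and $\lambda_0>0$.

(i) If \eqref{Dio} holds for some $c_0>0$, then $\mu$ satisfies \eqref{Pen}, and Theorem \ref{th1} applies.

(ii) If \eqref{Dio} holds for no $c_0>0$, then for every $\varepsilon>0$ there is $\delta_*>0$ with the following property. For every $T>0$, system \eqref{VP} has a smooth solution $F\geq0$ on $[0,T]$ such that
\[
\|F_0-\mu\|_{\lambda_0}\leq\varepsilon\qquad\text{and}\qquad\|E(T)\|_{L^2}\geq\delta_*.
\]
\end{theorem}

\begin{remark}
For $d=3$, condition \eqref{Dio} says that the linear form $k\mapsto w\cdot k$ is badly approximable. An example is the direction of $(1,2^{1/3},4^{1/3})$. Such directions are dense and form a null set of full Hausdorff dimension \cite{Schmidt}. By Dirichlet's theorem, no direction satisfies \eqref{Dio} with an exponent below $2$. Thus the exponents $r>2$ allowed in the fluid results, which cover almost every $w$, do not suffice in the kinetic problem. For $d=2$, condition \eqref{Dio} holds for almost every $w$ by the Borel--Cantelli lemma. For $d=1$, it holds whenever $w_1\neq0$.
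\end{remark}

\begin{remark}
The range $s>\frac13$ is the one obtained in \cite{BMM,GNR} for $w=0$, and it includes analytic data. The endpoint $s=\frac13$ is not treated. Theorem \ref{th2}(ii) excludes every decay rate that is uniform on a neighborhood of $\mu$. When $w\cdot k\neq0$ for all $k\neq0$, it does not assert that some individual solution fails to decay eventually.
\end{remark}

The strategy can be seen on the linearized problem, which reduces to
\[
\rho_k(t)+\int_0^tK_k(t-\tau)\rho_k(\tau)\,d\tau=\hat f_0(k,\xi_k(t)).
\]
The density is small whenever $|\xi_k(t)|$ is large, and
\[
|\xi_k(t)|^2=|w\cdot k|^2t^2+4|w\times k|^2\sin^2(t/2).
\]
The first term is phase mixing along the field. Used alone, it gives $\|K_k\|_{L^1}\lesssim|k|^{-1}|w\cdot k|^{-1}$, which is unbounded on $\Z^3$ for every $w$. The second term is produced by the gyration of the velocity around $w$, and plays the role of the perpendicular dissipation in \cite{LQ}. It vanishes once in every period, but it is large outside a fraction $|w\times k|^{-1}$ of the period. Keeping both terms, we obtain
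\begin{equation}\label{key}
\|K_k\|_{L^1}\lesssim\frac1{|k|^2}\Big(1+\frac1{|w\cdot k|}\Big),
\end{equation}
see Lemma \ref{mix}. This is bounded exactly under \eqref{Dio}. The same gain gives a uniform resolvent estimate (Lemma \ref{res}) and controls the nonlinear interactions with small divisors. The remaining interactions are plasma echoes, and we show that they involve small divisors only through the difference of the two frequencies (Lemma \ref{echo}). The framework for the nonlinear estimates, with a bounded profile, a decaying density and a decreasing Gevrey radius, is taken from \cite{MV,BMM,GNR}.

When \eqref{Dio} fails, the right-hand side of \eqref{key} is unbounded, and an arbitrarily small ring of fast particles destabilizes the Maxwellian. Ring instabilities are classical in plasma physics \cite{DGH}. To pass from linear to nonlinear instability we use an expansion in powers of the growing mode, as in \cite{Grenier}, and prove that it converges.

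The paper is arranged as follows. Section \ref{sec2} contains the mixing inequality and the resolvent estimate. The a priori estimates are derived in Section \ref{sec3}. Theorems \ref{th1} and \ref{th2} are proved in Sections \ref{sec4} and \ref{sec5}.

\section{Preliminaries}\label{sec2}

Write $a_k:=w\cdot k$, $p_k:=|w\times k|$ and $z_k(t):=(k,\xi_k(t))$. Since $e^{tJ}$ is a rotation about $w$ with unit angular speed,
\begin{equation}\label{helix}
\xi_k(t)=a_kt\,w+(e^{-tJ}-I)(k\times w),\qquad k\cdot\xi_k(t)=a_k^2t+p_k^2\sin t .
\end{equation}
The vector $\xi_k(t)$ is linear in $k$, and
\begin{equation}\label{cocycle}
\begin{gathered}
\xi_k(t)-\xi_k(\tau)=e^{-\tau J}\xi_k(t-\tau),\\
|\xi_k(t)|\leq\min\{|k|t,\ |a_k|t+2|k|\}\qquad(t\geq0).
\end{gathered}
\end{equation}

We start with the inequality that combines the parallel and the perpendicular mixing.

\begin{lemma}\label{mix}
If $a_k\neq0$, then
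\[
Q_k:=\sup_{\eta\in\R^3}\int_\R\jb{\eta-\xi_k(t)}^{-4}dt\lesssim\frac1{|k|}\Big(1+\frac1{|a_k|}\Big).
\]
\end{lemma}

\begin{proof}
If $|a_k|\geq|k|/2$, the integral is at most $\int_\R\jb{w\cdot\eta-a_kt}^{-4}dt\lesssim|k|^{-1}$. Otherwise $p_k\geq|k|/2$. Identify $w^\perp$ with $\mathbb C$. By \eqref{helix}, for some $\eta'\in\mathbb C$,
\[
\jb{\eta-\xi_k(t)}^{-4}\leq\jb{w\cdot\eta-a_kt}^{-2}\jb{\eta'-p_ke^{it}}^{-2}.
\]
Let $p_ke^{it_0}$ be a point of the circle nearest to $\eta'$. Then $|\eta'-p_ke^{it}|\geq\frac12p_k|e^{it}-e^{it_0}|$. Hence the last factor has integral $\lesssim p_k^{-1}$ on each interval $I_j=[2\pi j,2\pi(j+1)]$. It remains to note that
\[
\sum_{j\in\Z}\sup_{t\in I_j}\jb{w\cdot\eta-a_kt}^{-2}\lesssim1+|a_k|^{-1}.\qedhere
\]
\end{proof}

Since $\jb{z_k(t)}\geq|k|^{2/3}(|a_k|t)^{1/3}$, we obtain the following.

\begin{corollary}\label{cor}
Under \eqref{Dio}, one has $Q_k\lesssim|k|$ and $\jb{z_k(t)}\gtrsim\jb t^{1/3}$ for all $k\neq0$ and $t\geq0$.
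\end{corollary}

Let $R_k$ be the resolvent kernel of $K_k$, defined by $R_k+K_k*R_k=-K_k$, where $*$ is convolution on $[0,\infty)$. The solution of $\rho+K_k*\rho=S$ is $\rho=S+R_k*S$.

\begin{lemma}\label{res}
Under the assumptions of Theorem \ref{th1}, uniformly in $k\neq0$,
\[
\int_0^\infty\jb{\xi_k(t)}^{-2}e^{\lambda_0\jb{\xi_k(t)}^s}|R_k(t)|\,dt\lesssim1.
\]
\end{lemma}

\begin{proof}
All norms are on $(0,\infty)$. Set $W=\jb{\xi_k}$, $B=e^{\lambda_0W^s}$ and $B_N=e^{\lambda_0\min\{W,N\}^s}$. We have $|K_k|\leq|k|^{-1}|\xi_k||\hat\mu(\xi_k)|$. Hence \eqref{mu} and Corollary \ref{cor} give
\begin{equation}\label{Kb}
\|WBK_k\|_{L^1}\lesssim|k|^{-1}Q_k\lesssim1,\qquad\|BK_k\|_{L^2}\lesssim|k|^{-1}Q_k^{1/2}.
\end{equation}
By \eqref{Pen} and the theorems of Paley--Wiener and Plancherel, $R_k\in L^2$ and
\begin{equation}\label{L2}
\|h\|_{L^2}\leq\kappa_0^{-1}\|h+K_k*h\|_{L^2}\qquad\text{for all }h\in L^2.
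\end{equation}
In particular, $\|R_k\|_{L^2}\lesssim\|K_k\|_{L^2}$.

For $x,y\geq1$ one has $|x^s-y^s|\leq\min\{|x-y|^s,\,|x-y|y^{s-1}\}$. Also $|W(t)-W(\tau)|\leq W(t-\tau)$ by \eqref{cocycle}. Therefore
\[
|B_N(t)-B_N(\tau)|\lesssim(WB)(t-\tau)\,(W^{s-1}B_N)(\tau),\qquad0\leq\tau\leq t.
\]
We apply \eqref{L2} to $h=B_NR_k$, and estimate the commutator by Young's inequality and \eqref{Kb}. This yields
\[
\|B_NR_k\|_{L^2}\lesssim\|BK_k\|_{L^2}+\|W^{s-1}B_NR_k\|_{L^2}.
\]
Since $s<1$, for each $\epsilon>0$ one has $W^{s-1}B_N\leq\epsilon B_N+C_\epsilon$, with $C_\epsilon$ independent of $k$ and $N$. Choosing $\epsilon$ small and letting $N\to\infty$, we get $\|BR_k\|_{L^2}\lesssim\|BK_k\|_{L^2}$. Thus
\[
\|W^{-2}BR_k\|_{L^1}\leq Q_k^{1/2}\|BR_k\|_{L^2}\lesssim|k|^{-1}Q_k\lesssim1.\qedhere
\]
\end{proof}

\section{A PRIORI ESTIMATES}\label{sec3}

Throughout this section the assumptions of Theorem \ref{th1} are in force. We replace $E$ in \eqref{VP} by its projection onto the modes $0<|l|\leq n$. Every derivative of this truncated field is bounded by a multiple of the conserved quantity $\|F\|_{L^1}$. So the truncated problem has a global solution, obtained by the classical fixed point argument on characteristics \cite{Dob}. On bounded time intervals, $|v|$ changes by a bounded amount along characteristics, and the derivatives of the flow are bounded. Hence $\jb v^2g\in C^1([0,\infty);H^N)$ for every $N$. Sums over $l$ run over $0<|l|\leq n$, and all constants are independent of $n$ and of the time $T$ below.

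Write $z=(k,\eta)$. The definition of $g$ gives $\hat f(t,k,\eta)=\hat g(t,k,\xi_k(t)+e^{-tJ}\eta)$. In particular, $\rho_k(t)=\hat g(t,z_k(t))$ for $k\neq0$. As $\mu$ is gyrotropic, the equation becomes
\begin{equation}\label{geq}
\partial_t\hat g(t,z)=-\sum_lc_l(t,z)\rho_l(t)\big[\hat g(t,z-z_l(t))+\mathbf 1_{k=l}\,\hat\mu(\eta-\xi_l(t))\big],
\end{equation}
where
\[
c_l(t,z):=|l|^{-2}\,e^{-tJ}l\cdot(\eta-\xi_k(t)).
\]
We integrate \eqref{geq} over $[0,t]$, evaluate at $z=z_k(t)$, and use \eqref{cocycle}. For $0<|k|\leq n$ this gives
\begin{equation}\label{Vol}
\rho_k+K_k*\rho_k=S_k,\qquad S_k(t):=\hat f_0(z_k(t))+\mathcal N_k(t),
\end{equation}
with $f_0=F_0-\mu$ and
\[
\mathcal N_k(t):=-\sum_l\int_0^t\frac{l\cdot\xi_k(t-\tau)}{|l|^2}\rho_l(\tau)\,\hat g\big(\tau,z_k(t)-z_l(\tau)\big)\,d\tau .
\]

Set $\nu=\frac13(\lambda_0-\lambda_\infty)$, $\delta=\min\{\frac s6,\frac{3s-1}2\}$, and
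\[
\lambda(t):=\lambda_\infty+\nu+\nu(1+t)^{-\delta},\qquad A_t(z):=\jb z^{20}e^{\lambda(t)\jb z^s}.
\]
Note that $\lambda_\infty+\nu<\lambda(t)\leq\lambda_0-\nu$, and that
\begin{equation}\label{prod}
A_t(z+z')\lesssim A_t(z)A_t(z')\big(\jb z^{-20}+\jb{z'}^{-20}\big).
\end{equation}
Let $\|\cdot\|$ be the norm of $L^2(\Z^d\times\R^3)$. The profile is measured by
\[
\mathcal E(t):=\sum_{|\alpha|\leq2}\|A_t\partial_\eta^\alpha\hat g(t)\|^2,\qquad Y(T):=\sup_{0\leq t\leq T}\mathcal E(t)^{1/2}.
\]
The density is measured by
\[
e_k(t):=|k|^{-1}A_t(z_k(t))|\rho_k(t)|,\qquad r_k:=\sup_{0\leq t\leq T}\jb t^3e_k(t),\qquad X(T):=\|r\|_{\ell^2},
\]
where $0<|k|\leq n$. Since $|\partial_\eta^\alpha A_t|\lesssim A_t$ and $H^2(\R^3)\subset L^\infty$, the sequence $G_k(t):=\sup_\eta A_t(k,\eta)|\hat g(t,k,\eta)|$ satisfies
\begin{equation}\label{G}
\|G(t)\|_{\ell^2}\lesssim\mathcal E(t)^{1/2}.
\end{equation}
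Moreover, $\mathcal E(0)^{1/2}\lesssim\varepsilon$.

\begin{lemma}\label{energy}
There is $\varepsilon_1>0$ such that $X(T)\leq\varepsilon_1$ implies $Y(T)\lesssim\varepsilon+X(T)$.
\end{lemma}

\begin{proof}
We drop $t$ from the notation, and put $h_\alpha=\partial_\eta^\alpha\hat g$ and $\varphi(z)=\jb z^s$. The only properties of $\varphi$ that we use are that it is a nondecreasing function of $\jb z$, is subadditive, and satisfies $1\leq\varphi\leq\jb z^s$ and $|\nabla\varphi|\lesssim\varphi/\jb z$. They hold uniformly for $\min\{\jb z,N\}^s$. The computation is therefore justified by first using this truncated exponent in the weight of $g$, and then letting $N\to\infty$.

By \eqref{geq},
\[
\partial_th_\alpha=-\mathcal Th_\alpha-L_\alpha-M_\alpha,\qquad
\mathcal Th(z):=\sum_lc_l(z)\rho_l\,h(z-z_l).
\]
Here $M_\alpha$ is the term containing $\hat\mu$, and $L_\alpha$ collects the terms in which one derivative falls on $c_l$, so that
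\[
|L_\alpha(z)|\lesssim\sum_l|l|^{-1}|\rho_l|\sum_{|\alpha'|<|\alpha|}|h_{\alpha'}(z-z_l)|.
\]
The function $c_l$ is linear in $z$ and vanishes at $z_l$. Thus, with $z':=z-z_l$,
\begin{equation}\label{cl}
c_l(z)=c_l(z'),\qquad|c_l(z)|\lesssim\jb t|l|^{-1}\jb{z'}.
\end{equation}
Since $c_{-l}=-c_l$, $z_{-l}=-z_l$ and $\rho_{-l}=\overline{\rho_l}$, the operator $\mathcal T$ is skew-symmetric. Setting $\mathcal D:=\sum_{|\alpha|\leq2}\|\varphi^{1/2}Ah_\alpha\|^2\geq\mathcal E$, we obtain
\begin{equation}\label{en}
\frac12\mathcal E'+|\lambda'|\mathcal D=-\re\sum_{|\alpha|\leq2}\big([A,\mathcal T]h_\alpha+AL_\alpha+AM_\alpha,\;Ah_\alpha\big)_{L^2}.
\end{equation}

We claim that
\begin{equation}\label{comm}
\jb{z'}|A(z)-A(z')|\lesssim A(z_l)A(z')\Big(\jb{z_l}^{-19}\varphi(z)^{1/2}\varphi(z')^{1/2}+\jb{z'}^{-19}\Big).
\end{equation}
Suppose first that $|z_l|\leq\frac12\jb{z'}$. On the segment from $z'$ to $z$, the values of $\jb\cdot$ and $\varphi$ are comparable to their values at $z'$, and
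\[
|\nabla A|\lesssim\jb{z'}^{-1}\varphi(z')A(z')e^{\lambda\varphi(z_l)}.
\]
The mean value theorem gives the first term in \eqref{comm}. If $|z_l|>\frac12\jb{z'}$, then $A(z)+A(z')\lesssim A(z_l)A(z')\jb{z'}^{-20}$, which gives the second term.

Next, $\jb k^{-2}\in\ell^2(\Z^d)$. Taking the $L^2_\eta$ norm first and then applying Young's inequality in $k$, we have
\begin{equation}\label{Young}
\Big\|\sum_le_l\big(\jb l^{-2}+\jb{k-l}^{-2}\big)|h(z-z_l)|\Big\|\lesssim\|e\|_{\ell^2}\|h\|.
\end{equation}
By \eqref{cl}, \eqref{comm} and \eqref{Young}, the commutator contributes at most $C\jb t\|e\|_{\ell^2}\mathcal D$ to \eqref{en}. By \eqref{prod}, \eqref{Young} and \eqref{mu},
\[
\|AL_\alpha\|\lesssim\|e\|_{\ell^2}\mathcal E^{1/2},\qquad\|AM_\alpha\|\lesssim\|e\|_{\ell^2}.
\]
Since $\|e(t)\|_{\ell^2}\leq X(T)\jb t^{-3}$, we arrive at
\[
\frac12\mathcal E'+\nu\delta(1+t)^{-1-\delta}\mathcal D\leq CX(T)\big(\jb t^{-2}\mathcal D+\jb t^{-3}\mathcal E^{1/2}\big).
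\]
If $\varepsilon_1$ is small, the first term on the right is absorbed. Integration in time completes the proof.
\end{proof}

To estimate the density, we use the gain from the decrease of $\lambda$,
\[
\Theta_k(t,\tau):=\frac{A_t(z_k(t))}{A_\tau(z_k(t))}=e^{-(\lambda(\tau)-\lambda(t))\jb{z_k(t)}^s},\qquad0\leq\tau\leq t.
\]
We have $\lambda(\tau)-\lambda(t)\gtrsim(t-\tau)\jb t^{-1-\delta}$. If $t\geq2$ and $\tau\leq t/2$, Corollary \ref{cor} therefore gives $\Theta_k\leq\exp(-ct^{s/3-\delta})\leq\exp(-ct^{s/6})$. Hence
\begin{equation}\label{gap1}
\Theta_k(t,\tau)\lesssim\jb t^{-5}\qquad\text{if }t\leq2\text{ or }\tau\leq t/2.
\end{equation}
Consequently, for all $0\leq\tau\leq t$,
\begin{equation}\label{gap2}
\frac{\jb t^3}{\jb\tau^3}\Theta_k(t,\tau)\lesssim1,\qquad
\frac{\jb t^3}{\jb\tau^3}\Theta_k(t,\tau)(t-\tau)\lesssim\jb\tau.
\end{equation}

The following lemma is the main nonlinear estimate.

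\begin{lemma}\label{echo}
For all $k,l\neq0$ and $t\geq0$,
\[
\int_0^t\frac{\jb t^3}{\jb\tau^3}\,\Theta_k(t,\tau)\,\frac{|\xi_k(t-\tau)|}{|k|}\,\jb{z_k(t)-z_l(\tau)}^{-20}d\tau\lesssim\jb{k-l}^{-4}.
\]
\end{lemma}

\begin{proof}
Put $m=k-l$ and $\Delta(\tau)=\xi_k(t)-\xi_l(\tau)$, so that $z_k(t)-z_l(\tau)=(m,\Delta)$. By \eqref{gap1} and $|\xi_k(t-\tau)|\leq|k|t$, the region where $t\leq2$ or $\tau\leq t/2$ contributes $\lesssim\jb m^{-20}$. We may thus assume that $t\geq2$ and $t/2\leq\tau\leq t$. From $\xi_k(t)-\xi_k(\tau)=\Delta-\xi_m(\tau)$ and \eqref{cocycle}, we get
\begin{equation}\label{split}
|\xi_k(t-\tau)|\leq|\Delta|+2|m|+|a_m|t.
\end{equation}

\emph{Case 1: $|a_m|t\leq4|\Delta|$.} This includes $m=0$. By \eqref{split}, $|\xi_k(t-\tau)|\lesssim\jb{m,\Delta}$. By Corollary \ref{cor}, the contribution is at most a constant times
\[
\frac{\jb m^{-15}}{|k|}\int_\R\jb{\Delta(\tau)}^{-4}d\tau\leq\frac{\jb m^{-15}Q_l}{|k|}\lesssim\jb m^{-15}\frac{|l|}{|k|}\lesssim\jb m^{-14}.
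\]

\emph{Case 2: $|a_m|t>4|\Delta|$.} Now $m\neq0$, and \eqref{split} gives $|\xi_k(t-\tau)|\lesssim|m|t$. We have
\[
w\cdot\Delta=a_kt-a_l\tau=a_k(t-\tau)+a_m\tau .
\]
The second expression shows that
\begin{equation}\label{sep}
|a_k|(t-\tau)\geq\tfrac14|a_m|t,
\end{equation}
and hence $|a_k|\geq\frac12|a_m|$. The first expression then gives $|a_l|\geq\frac14|a_m|\gtrsim|m|^{-2}$. So, if this case occurs at all, Lemma \ref{mix} yields
\[
Q_l\lesssim|m|^2|l|^{-1}\lesssim|m|^3|k|^{-1}.
\]
Furthermore, by \eqref{sep}, \eqref{Dio} and $|a_k|\leq|k|$,
\[
(\lambda(\tau)-\lambda(t))\jb{z_k(t)}^s\gtrsim\frac{t-\tau}{t^{1+\delta}}(|a_k|t)^s\gtrsim|m|^{-2}\,t^{s-\delta}\,|k|^{s-1}.
\]
Let $q=1/(s-\delta)$. The choice of $\delta$ ensures that $q\leq4$ and $(1-s)q\leq2$. Since $e^{-x}\lesssim x^{-q}$, we get $\Theta_k(t,\tau)\lesssim|m|^8|k|^2t^{-1}$. The contribution of this case is therefore at most a constant times
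\[
\frac{|m|^8|k|^2}{t}\cdot\frac{|m|t}{|k|}\cdot\jb m^{-16}Q_l\lesssim\jb m^{-4}.\qedhere
\]
\end{proof}

\begin{lemma}\label{dens}
If $Y(T)<\infty$, then $X(T)\lesssim\varepsilon+X(T)Y(T)$.
\end{lemma}

\begin{proof}
For a function $S$ on $[0,T]$, write
\[
[S]_k:=\sup_{0\leq t\leq T}\jb t^3|k|^{-1}A_t(z_k(t))|S(t)|,
\]
so that $r_k=[\rho_k]_k$. By \eqref{cocycle}, \eqref{prod} and \eqref{gap2},
\[
\jb t^3A_t(z_k(t))\lesssim\jb\tau^3A_\tau(z_k(\tau))\,A_0(0,\xi_k(t-\tau)).
\]
Since $\lambda(0)<\lambda_0$, one has $A_0(0,\xi)\lesssim\jb\xi^{-2}e^{\lambda_0\jb\xi^s}$. Thus \eqref{Vol} and Lemma \ref{res} give $r_k\lesssim[S_k]_k$.

By \eqref{gap2} with $\tau=0$, the initial term satisfies $[\hat f_0(z_k(\cdot))]_k\lesssim G_k(0)$. Its $\ell^2$ norm is $\lesssim\varepsilon$ by \eqref{G}. For the nonlinear term, \eqref{prod} shows that $\jb t^3|k|^{-1}A_t(z_k(t))|\mathcal N_k(t)|$ is at most a constant times
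\[
\sum_lr_l\int_0^t\frac{\jb t^3}{\jb\tau^3}\Theta_k\frac{|\xi_k(t-\tau)|}{|k|}G_{k-l}(\tau)\Big(\jb{z_l(\tau)}^{-20}+\jb{z_k(t)-z_l(\tau)}^{-20}\Big)d\tau .
\]
For the first summand we use $|\xi_k(t-\tau)|\leq|k|(t-\tau)$, the second bound in \eqref{gap2}, and the inequality $\jb{z_l(\tau)}^{-20}\lesssim\jb l^{-2}\jb\tau^{-3}$ from Corollary \ref{cor}. For the second summand we use \eqref{G} and Lemma \ref{echo}. Thus
\[
[\mathcal N_k]_k\lesssim\int_0^T\jb\tau^{-2}\sum_l\jb l^{-2}r_l\,G_{k-l}(\tau)\,d\tau+Y(T)\sum_l\jb{k-l}^{-4}r_l .
\]
By the inequalities of Minkowski and Young and by \eqref{G}, the right-hand side has $\ell^2$ norm $\lesssim X(T)Y(T)$.
\end{proof}

We can now close the estimates.

\begin{proposition}\label{apriori}
If $\varepsilon_0$ is small enough, then $X(T)+Y(T)\lesssim\varepsilon$ for all $T\geq0$ and all $n$.
\end{proposition}

\begin{proof}
The function $X$ involves finitely many modes, so it is continuous, and $X(0)\lesssim\varepsilon$. As long as $X\leq\varepsilon_1$, Lemmas \ref{energy} and \ref{dens} give $X\leq C\varepsilon+CX(\varepsilon+X)$. For small $\varepsilon_0$, a continuity argument shows that $X\leq2C\varepsilon<\varepsilon_1$ for all time. Lemma \ref{energy} then bounds $Y$.
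\end{proof}

\section{PROOF OF THEOREM \ref{th1}}\label{sec4}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $g^{(n)}$ be the profiles of the truncated problems. By Proposition \ref{apriori},
\begin{equation}\label{final}
\|g^{(n)}(t)\|_{\lambda_\infty+\nu}\lesssim\varepsilon,\qquad
|\rho_k^{(n)}(t)|\lesssim\varepsilon e^{-(\lambda_\infty+\nu)\jb{z_k(t)}^s}\quad(0<|k|\leq n).
\end{equation}
From \eqref{geq}, \eqref{cl}, \eqref{final} and Corollary \ref{cor}, we deduce
\begin{equation}\label{dt}
\|\partial_tg^{(n)}(t)\|_{\lambda_\infty}\lesssim\jb t\sum_le^{\lambda_\infty\jb{z_l(t)}^s}|\rho_l^{(n)}(t)|\lesssim\varepsilon e^{-ct^{s/3}}.
\end{equation}
For each $k$, the functions $\hat g^{(n)}(\cdot,k,\cdot)$ are therefore bounded and equicontinuous in $(t,\eta)$. Along a subsequence they converge locally uniformly, for every $k$, and so do the $\rho_k^{(n)}$. By \eqref{final}, we can pass to the limit in the time integral of \eqref{geq}. The limit solves \eqref{geq} without truncation, and satisfies \eqref{final} by weak lower semicontinuity. It then also satisfies \eqref{dt}, and it defines a smooth solution of \eqref{VP}. The bounds in (i) follow from \eqref{final}. Those in (ii) follow from \eqref{final}, Corollary \ref{cor} and integration of \eqref{dt}.

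It remains to prove uniqueness. Let $F$ and $F'$ be two solutions in the stated class with the same data, and put $y=\|\jb v^2(F-F')\|_{L^2}$. The magnetic term preserves $|v|$, so
\[
y'\lesssim\|E\|_{L^\infty}y+\|E-E'\|_{L^2}\|\jb v^2\nabla_vF'\|_{L^\infty_xL^2_v}.
\]
Since $\|E-E'\|_{L^2}\lesssim y$, Gronwall's inequality gives $y=0$.
\end{proof}

\section{PROOF OF THEOREM \ref{th2}}\label{sec5}

Write $v_\parallel=w\cdot v$ and $v_\perp=v-v_\parallel w$. For $\vartheta>0$, set
\[
N_\vartheta(u):=\frac{e^{-u^2/(2\vartheta)}}{\sqrt{2\pi\vartheta}},\qquad
\Gamma_\vartheta(\omega):=\int_0^\infty e^{-\omega t-\vartheta t^2/2}dt .
\]
Both parts of the theorem rely on the behavior of $D_k$ near the integer multiples of the gyration frequency.

\begin{lemma}\label{twoscale}
Let $h$ be a real radial function on $w^\perp$ whose Fourier transform, viewed as a function $\hat h(S)$ of $S=|\eta_\perp|$, has Gaussian decay. Let $\bar h$ be its one-dimensional marginal. Define $K_k$ by \eqref{KD} with $h(v_\perp)N_\vartheta(v_\parallel)$ in place of $\mu$, and let $\widetilde K_k$ be its Laplace transform. Suppose that $a_k\neq0$. Then, for $y\in\R\setminus\Z$,
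\begin{equation}\label{far}
|\widetilde K_k(iy)|\lesssim\frac1{|k|^2\operatorname{dist}(y,\Z)}.
\end{equation}
For $j\in\Z$ and $\re\omega\geq0$,
\begin{equation}\label{near}
\widetilde K_k(ij+|a_k|\omega)=\frac{i\,b(j,p_k)}{|k|^2|a_k|}\Gamma_\vartheta(\omega)+O\Big(\frac{1+|\omega|}{|k|^2}\Big).
\end{equation}
Here $b(j,p)$ is real, and $b(j,p)\to\bar h'(u)$ as $p\to\infty$ and $j/p\to u$. The constants depend only on $h$ and $\vartheta$.
\end{lemma}

\begin{proof}
Write $a=a_k$ and $p=p_k$. By \eqref{helix},
\[
|k|^2K_k(t)=(a^2t+p^2\sin t)\,\hat h\big(2p|\sin\tfrac t2|\big)\,e^{-\vartheta a^2t^2/2}.
\]
The term containing $a^2t$ is $O(1)$ in $L^1(0,\infty)$. The other term is $P(t)e^{-\vartheta a^2t^2/2}$, where $P(t):=p^2\sin t\;\hat h(2p|\sin\frac t2|)$ is real, odd and $2\pi$-periodic. The substitution $S=2p\sin\frac t2$ gives
\[
\int_0^{2\pi}|P|\,dt\leq2\int_0^\infty S|\hat h(S)|\,dS\lesssim1.
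\]
Summing a geometric series over the periods, we find $|\int_0^te^{-iy\tau}P\,d\tau|\lesssim\operatorname{dist}(y,\Z)^{-1}$. An integration by parts then gives \eqref{far}.

The mean of $e^{-ijt}P$ is purely imaginary, and we call it $ib(j,p)$. The primitive of $e^{-ijt}P-ib$ that vanishes at $0$ is $O(1)$. The function $e^{-|a|\omega t-\vartheta a^2t^2/2}$ has integral $|a|^{-1}\Gamma_\vartheta(\omega)$ and total variation $O(1+|\omega|)$ on $(0,\infty)$. Another integration by parts gives \eqref{near}. Finally, substituting $t=S/p$ and using dominated convergence,
\[
ib(j,p)=\frac1{2\pi}\int_{-\pi}^\pi e^{-ijt}P\,dt\longrightarrow\frac1{2\pi}\int_\R e^{-iuS}S\,\hat h(|S|)\,dS=i\bar h'(u).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}(i)]
Condition \eqref{mu} holds with any $\lambda_1$, so only \eqref{Pen} has to be checked.

First fix $k$. By \eqref{helix}, $K_k=-\sigma_k\Psi'$, where $\sigma_k=n_0/(\theta|k|^2)$ and
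\[
\Psi(t)=e^{-\theta a_k^2t^2/2}\,e^{-\theta p_k^2(1-\cos t)}.
\]
Expanding the exponential shows that the second factor has nonnegative Fourier coefficients. Hence $\Psi(t)=\int_\R\cos(yt)m(y)\,dy$, where $m>0$ is a mixture of Gaussians centered at the integers. For $\re\zeta>0$, it follows that
\[
\re\big(\zeta D_k(\zeta)\big)=\re\zeta+\sigma_k\int_\R y^2\re\frac{\zeta}{\zeta^2+y^2}\,m(y)\,dy>0 .
\]
On the imaginary axis, $D_k(0)=1+\sigma_k$, and $\im D_k(iy)=-\pi\sigma_k\,y\,m(y)\neq0$ for $y\neq0$. Also $D_k\to1$ at infinity in the closed right half-plane. Thus $|D_k|$ has a positive infimum there. By the maximum principle for $1/D_k$, this equals its infimum on the imaginary axis.

If \eqref{Pen} failed, there would therefore be a sequence with $|k|\to\infty$ and $D_k(iy)\to0$. Write $y=j+|a_k|x$, where $j$ is an integer nearest to $y$. Since $|\widetilde K_k(iy)|\to1$, estimates \eqref{far} and \eqref{Dio} show that $x$ stays bounded. By \eqref{near},
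\[
D_k(iy)=1+i\Lambda\,\Gamma_\theta(ix)+o(1)
\]
with $\Lambda$ real. As $\Gamma_\theta$ is bounded on the imaginary axis, $|\Lambda|\gtrsim1$. But then
\[
\im D_k(iy)=\Lambda\sqrt{\pi/(2\theta)}\,e^{-x^2/(2\theta)}+o(1)
\]
does not tend to zero. This is a contradiction.
\end{proof}

For part (ii) we need two more lemmas. The first produces unstable equilibria near $\mu$.

\begin{lemma}\label{ring}
Assume that $a_k\neq0$ for all $k\neq0$, and that $\inf_{k\neq0}|k|^2|a_k|=0$. For every $\varepsilon>0$, there is a gyrotropic $\mu_1\geq0$ with $\|\mu_1-\mu\|_{\lambda_0}\leq\varepsilon/2$ such that
\begin{itemize}
\item[(a)] $\partial^\alpha\hat\mu_1$ has Gaussian decay for $|\alpha|\leq2$;
\item[(b)] for some $k\neq0$, the function $D_k$ associated with $\mu_1$ has a zero with $\re\zeta>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\mu=h_0(v_\perp)N_\theta(v_\parallel)$, so that $\bar h_0=n_0N_\theta$. Let $h$ be the convolution of the standard Gaussian on $w^\perp$ with the uniform probability measure on the circle of radius $L\gg1$. Its marginal is
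\[
\bar h(u)=\frac1{2\pi}\int_0^{2\pi}N_1(u-L\cos\psi)\,d\psi .
\]
One has $\bar h(L)\gtrsim L^{-1/2}$, from the range $|\psi|\leq L^{-1/2}$, and $\bar h(L/2)\lesssim L^{-1}$. So $\bar h'(u)\gtrsim L^{-3/2}$ for some $u\in(L/2,L)$. Set
\[
\mu_1:=\mu+\epsilon_L\,h(v_\perp)N_{\theta/4}(v_\parallel),\qquad
\epsilon_L:=-\frac{3\bar h_0'(u)}{4\bar h'(u)}>0 .
\]
Then (a) holds, and
\[
\|\mu_1-\mu\|_{\lambda_0}\lesssim L^2\epsilon_L\lesssim L^{9/2}e^{-L^2/(8\theta)}.
\]
We fix $L$ so large that this norm is at most $\varepsilon/2$.

Take a sequence of modes with $|k|^2|a_k|\to0$. Along it, $a_k\to0$ and $p_k\to\infty$. Let $j=\lfloor up_k\rfloor$. By \eqref{near}, locally uniformly in $\re\omega>0$,
\[
|k|^2|a_k|\,D_k(ij+|a_k|\omega)\longrightarrow i\bar h_0'(u)\Big(\Gamma_\theta(\omega)-\frac34\Gamma_{\theta/4}(\omega)\Big).
\]
The bracket is real for real $\omega$. It is negative at $\omega=0$, since $\Gamma_{\theta/4}(0)=2\Gamma_\theta(0)$, and it behaves like $1/(4\omega)$ as $\omega\to+\infty$. Hence it has a positive zero, and Hurwitz's theorem gives (b).
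\end{proof}

The second lemma constructs a solution that emerges from $\mu_1$.

\begin{lemma}\label{ancient}
In the setting of Lemma \ref{ring}, system \eqref{VP} has a smooth solution $F\geq0$ on an interval $(-\infty,t_0]$ such that $E(t_0)\neq0$ and $\|F(t)-\mu_1\|_{\lambda_0}\leq\varepsilon/2$ for all $t\leq t_0$.
\end{lemma}

\begin{proof}
In this proof $K_k$ and $D_k$ are those of $\mu_1$. Let $k$ be as in Lemma \ref{ring}(b). Lemma \ref{mix} gives $\|K_{mk}\|_{L^1}\lesssim m^{-2}$ for $m\in\Z\setminus\{0\}$. Also, each $D_{mk}$ is entire and tends to $1$ at infinity in the closed right half-plane. So the functions $D_{mk}$ have finitely many zeros there in total. Let $\zeta$ be one with the largest real part $\gamma>0$. Replacing $k$ by a multiple, we have $D_k(\zeta)=0$ and
\begin{equation}\label{low}
\inf\{|D_{mk}(\zeta')|:\ m\neq0,\ \re\zeta'\geq2\gamma\}>0 .
\end{equation}

For $\beta=(\beta_1,\beta_2)\in\mathbb N_0^2\setminus\{0\}$, let $k_\beta=(\beta_1-\beta_2)k$ and $\zeta_\beta=\beta_1\zeta+\beta_2\bar\zeta$. We look for
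\begin{equation}\label{series}
F=\mu_1+\sum_\beta e^{\zeta_\beta t+ik_\beta\cdot x}f_\beta(v).
\end{equation}
Put $\ell_\beta(\eta)=k_\beta\cdot\eta/|k_\beta|^2$ if $k_\beta\neq0$. If $k_\beta=0$, put $\ell_\beta=0$ and $D_{k_\beta}=1$. In the Fourier variable, the resolvent of the free flow on the mode $k_\beta$ is
\[
\mathcal G_\beta H(\eta):=\int_0^\infty e^{-\zeta_\beta t}H\big(e^{-tJ}\eta+\xi_{k_\beta}(t)\big)\,dt .
\]
Hence \eqref{series} solves \eqref{VP} term by term if $\rho_\beta=\hat f_\beta(0)$ and
\begin{equation}\label{rec}
\hat f_\beta=-\mathcal G_\beta\big(\rho_\beta\ell_\beta\hat\mu_1+H_\beta\big),\qquad
H_\beta:=\sum_{\beta'+\beta''=\beta}\rho_{\beta'}\ell_{\beta'}\hat f_{\beta''}.
\end{equation}
Given \eqref{rec}, the condition $\rho_\beta=\hat f_\beta(0)$ is equivalent to
\[
D_{k_\beta}(\zeta_\beta)\rho_\beta=-\mathcal G_\beta H_\beta(0).
\]
For $|\beta|=1$ both sides vanish, and we take $\rho_\beta=1$. For $|\beta|\geq2$ this equation determines $\rho_\beta$, by \eqref{low}. Exchanging $\beta_1$ and $\beta_2$ conjugates $f_\beta$, so the series is real.

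To prove convergence, let $\varkappa=\gamma/(4|k|)$ and
\[
W_j(\eta):=e^{-2\varkappa|\eta|}\sum_{m=0}^j\frac{(\varkappa|\eta|)^m}{m!},\qquad
|H|_j:=\max_{|\alpha|\leq2}\sup_\eta\frac{|\partial^\alpha H(\eta)|}{W_j(\eta)}.
\]
These weights are radial, increase with $j$, and satisfy
\[
e^{-2\varkappa|\eta|}\leq W_j\leq e^{-\varkappa|\eta|},\qquad|\nabla\log W_j|\leq2\varkappa,\qquad\varkappa|\eta|W_{j-1}\leq jW_j .
\]
Let $j=|\beta|$. Since $|\xi_{k_\beta}(t)|\leq j|k|t$, the second property gives
\[
|\mathcal G_\beta H|_j\lesssim|H|_j\int_0^\infty e^{-j\gamma t+j\gamma t/2}dt\lesssim j^{-1}|H|_j .
\]
The third property gives $|\ell_{\beta'}H|_j\lesssim j|H|_{j''}$ for $j''<j$, and the first gives $|\ell_\beta\hat\mu_1|_j\lesssim1$. Moreover $|\rho_{\beta'}|\leq|\hat f_{\beta'}|_{|\beta'|}$, and $|\rho_\beta|\lesssim|\mathcal G_\beta H_\beta|_j$ for $j\geq2$. Therefore $x_j:=\sum_{|\beta|=j}|\hat f_\beta|_j$ satisfies
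\[
x_1\leq C,\qquad x_j\leq C\sum_{m=1}^{j-1}x_mx_{j-m}\quad(j\geq2).
\]
Comparison with the Catalan numbers gives $x_j\leq M^j$ for some $M$. As $s<1$ and $W_j\leq e^{-\varkappa|\eta|}$, the terms of order $j$ in \eqref{series} have total $\|\cdot\|_{\lambda_0}$ norm at most $(M'e^{\gamma t})^j$, for some $M'$.

For sufficiently negative $t$, the series thus converges, can be differentiated term by term, and solves \eqref{VP}. Moreover $\|F(t)-\mu_1\|_{\lambda_0}\lesssim e^{\gamma t}$, and the $k$-th Fourier coefficient of the density is $e^{\zeta t}(1+O(e^{\gamma t}))$. It remains to take $t_0$ sufficiently negative and to check the sign of $F$. The infimum of $F(t)$ is constant in time, because $F$ is transported by the characteristic flow. Since $F(t)\to\mu_1\geq0$ uniformly as $t\to-\infty$, we have $F\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}(ii)]
Suppose first that $a_k\neq0$ for all $k\neq0$. Let $F$ be the solution from Lemma \ref{ancient}. The translate $F(t+t_0-T)$, $0\leq t\leq T$, has the required properties, with $\delta_*=\|E(t_0)\|_{L^2}$.

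Suppose now that $a_k=0$ for some $k\neq0$. For a potential of the form $\phi=\Phi(k\cdot x)$, the quantities $\frac12|v|^2+\phi$ and $k\cdot x+(w\times k)\cdot v$ are constant along characteristics. Hence
\[
F=\mu(v)\,e^{-\Phi(k\cdot x)/\theta}\Big(1+\epsilon\cos\big(k\cdot x+(w\times k)\cdot v\big)\Big)
\]
is a stationary solution of \eqref{VP}, provided that $\Phi$ is $2\pi$-periodic and
\[
-|k|^2\Phi''(y)=n_0e^{-\Phi(y)/\theta}\big(1+\epsilon e^{-\theta|k|^2/2}\cos y\big)-n_0 .
\]
The operator $-|k|^2\partial_y^2+n_0/\theta$ has a bounded inverse on the Banach algebra with norm $\sum_je^{|j|}|\hat\Phi(j)|$. For small $\epsilon>0$, the contraction principle therefore gives a real solution $\Phi=O(\epsilon)$ in this algebra. The equation shows that $\Phi$ is not constant. Thus $F\geq0$, $\|F-\mu\|_{\lambda_0}\lesssim\epsilon$, and $E$ is nonzero and independent of time. Choosing $\epsilon$ small completes the proof.
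\end{proof}

\begin{thebibliography}{99}

\bibitem{Bed} Bedrossian, J.: {\it Nonlinear echoes and Landau damping with insufficient regularity,} Tunis. J. Math., {\bf 3} (2021), 121--205.

\bibitem{BMM} Bedrossian, J.; Masmoudi, N.; Mouhot, C.: {\it Landau damping: paraproducts and Gevrey regularity,} Ann. PDE, {\bf 2} (2016), Art. 4.

\bibitem{BW} Bedrossian, J.; Wang, F.: {\it The linearized Vlasov and Vlasov--Fokker--Planck equations in a uniform magnetic field,} J. Stat. Phys., {\bf 178} (2020), 552--594.

\bibitem{Bern} Bernstein, I. B.: {\it Waves in a plasma in a magnetic field,} Phys. Rev., {\bf 109} (1958), 10--21.

\bibitem{CDRW} Charles, F.; Despr\'es, B.; Rege, A.; Weder, R.: {\it The magnetized Vlasov--Amp\`ere system and the Bernstein--Landau paradox,} J. Stat. Phys., {\bf 183} (2021), Paper No. 23.

\bibitem{CZZ} Chen, W.; Zhang, Z.; Zhou, J.: {\it Global well-posedness for the 3-D MHD equations with partial diffusion in periodic domain,} Sci. China Math., {\bf 65} (2022), 309--318.

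\bibitem{Dob} Dobrushin, R. L.: {\it Vlasov equations,} Funct. Anal. Appl., {\bf 13} (1979), 115--123.

\bibitem{DGH} Dory, R. A.; Guest, G. E.; Harris, E. G.: {\it Unstable electrostatic plasma waves propagating perpendicular to a magnetic field,} Phys. Rev. Lett., {\bf 14} (1965), 131--133.

\bibitem{Grenier} Grenier, E.: {\it On the nonlinear instability of Euler and Prandtl equations,} Comm. Pure Appl. Math., {\bf 53} (2000), 1067--1091.

\bibitem{GNR} Grenier, E.; Nguyen, T. T.; Rodnianski, I.: {\it Landau damping for analytic and Gevrey data,} Math. Res. Lett., {\bf 28} (2021), 1679--1702.

\bibitem{IPWW} Ionescu, A. D.; Pausader, B.; Wang, X.; Widmayer, K.: {\it Nonlinear Landau damping and wave operators in sharp Gevrey spaces,} arXiv preprint (2024).

\bibitem{Landau} Landau, L. D.: {\it On the vibrations of the electronic plasma,} J. Phys. (USSR), {\bf 10} (1946), 25--34.

\bibitem{LQ} Li, J.; Qiao, L.: {\it Global well-posedness of the inviscid resistive isentropic compressible MHD system,} arXiv preprint (August 2025).

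\bibitem{LZ} Lin, Z.; Zeng, C.: {\it Small BGK waves and nonlinear Landau damping,} Comm. Math. Phys., {\bf 306} (2011), 291--331.

\bibitem{Ma} Ma, X.: {\it Cyclotron damping along an uniform magnetic field,} arXiv preprint (2018).

\bibitem{MV} Mouhot, C.; Villani, C.: {\it On Landau damping,} Acta Math., {\bf 207} (2011), 29--201.

\bibitem{Penrose} Penrose, O.: {\it Electrostatic instabilities of a uniform non-Maxwellian plasma,} Phys. Fluids, {\bf 3} (1960), 258--265.

\bibitem{QSWX} Qiao, L.; Sun, J.; Wu, J.; Xu, F.: {\it Stabilization by a background magnetic field: global well-posedness of the full compressible viscous non-resistive MHD system without heat-conductivity,} arXiv:2609.01488.

\bibitem{QWXZ} Qiao, L.; Wu, J.; Xu, F.; Zhai, X.: {\it Stabilization by a background magnetic field: global well-posedness of the compressible isentropic ideal MHD equations with velocity damping,} arXiv:2605.04462.

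\bibitem{Schmidt} Schmidt, W. M.: {\it Badly approximable systems of linear forms,} J. Number Theory, {\bf 1} (1969), 139--154.

\bibitem{WXZ} Wu, J.; Xu, F.; Zhai, X.: {\it Magnetic stabilization of compressible flows: global existence in 3D inviscid non-isentropic MHD equations,} arXiv:2507.00888.

\end{thebibliography}
\end{document}
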